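\documentclass[twoside,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,times,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\dd}{\mathrm d}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\Fix}{\mathrm{Fix}}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\title{Two or infinitely many brake orbits in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
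Let $(Y,\lambda)$ be a closed connected contact $3$-manifold, with an involution that reverses $\lambda$ and has a fixed point. We prove that either the Reeb flow has exactly two periodic orbits, both symmetric, or the number of symmetric periodic orbits of period at most $T$ grows at least like $T^2$. No convexity, nondegeneracy or topological assumption is made. We deduce that a compact regular potential well of a system with two degrees of freedom contains either exactly two or infinitely many \emph{brake orbits}, and that Seifert's conjecture holds for every reversible star-shaped hypersurface of $\R^4$. The proof uses the Weyl law for spectral invariants and a reflection argument on surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper combines spectral invariants of contact forms with the topology of surfaces in order to count the symmetric periodic orbits of a reversible Reeb flow in dimension three. The count applies to the brake orbits of Hamiltonian systems with two degrees of freedom. We begin with the definitions. Manifolds, forms and Hamiltonians are of class $C^\infty$.

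\subsection{Symmetric orbits in real contact manifolds}
Let $Y$ be a closed connected $3$-manifold, $\lambda$ a contact form on $Y$, $X$ its Reeb vector field and $\varphi^t$ the flow of $X$. A \emph{periodic orbit} is regarded as an embedded circle $\gamma$, and $T_\gamma$ denotes its least period. Thus, iterates are never counted. Points of periodic orbits are called \emph{periodic points}.

\begin{defin}
A \emph{real structure} on $(Y,\lambda)$ is a smooth involution $\Rcal$ with $\Rcal^*\lambda=-\lambda$. We set $\Lambda=\Fix(\Rcal)$. A periodic orbit is \emph{symmetric} if it is $\Rcal$-invariant.
\end{defin}

\begin{rem}\label{rem:basic}
One has $\Rcal\varphi^t=\varphi^{-t}\Rcal$, and $\Lambda$ is a finite union of Legendrian circles. If $x$ and $\varphi^t(x)$ lie in $\Lambda$, then $\varphi^{2t}(x)=x$. A periodic orbit is symmetric if and only if it meets $\Lambda$, and then it does so in exactly two points.
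\end{rem}

\begin{defin}
An \emph{admissible arc} is a nonempty connected open subset $I\subset\Lambda$ whose frontier in $\Lambda$ consists of periodic points. In particular, each component of $\Lambda$ is admissible. We denote by $N_I(T)\le+\infty$ the number of periodic orbits that meet $I$ and have period at most $T$.
\end{defin}

Let us recall what is known. If $\Lambda\neq\emptyset$, one symmetric orbit exists by the chord theorem of Hutchings and Taubes \cite{HT}. Frauenfelder and Kang \cite{FK} proved that there are two or infinitely many on the tight $3$-sphere, provided that the flow is \emph{dynamically convex}. They use an invariant disk-like surface of section and a theorem of Kang \cite{Kang} on reversible maps. For periodic orbits without symmetry, the alternative ``two or infinitely many'' is known for nondegenerate forms \cite{CDR}, and for contact structures with torsion first Chern class \cite{CHHL2}. These two theorems give no information on the orbits that meet $\Lambda$.

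The central result of the paper has no assumption on the flow.

\begin{teo}\label{thm:main}
Let $\Rcal$ be a real structure on the closed connected contact $3$-manifold $(Y,\lambda)$, with $\Lambda\ne\emptyset$. Then one of the following holds:
\begin{itemize}
\item[(a)] the Reeb flow has exactly two periodic orbits, and both are symmetric;
\item[(b)] for every admissible arc $I\subset\Lambda$,
\[\liminf_{T\to\infty}\frac{N_I(T)}{T^2}>0.\]
\end{itemize}
\end{teo}

In case (a), $Y$ is a sphere or a lens space and both orbits are irrationally elliptic, by \cite{CHHL1}. As soon as there is a third periodic orbit, or a nonsymmetric one, every component of $\Lambda$ carries infinitely many symmetric orbits. Moreover, between any two periodic points of a component there is then a further one.

\subsection{On surfaces of section for degenerate flows}
The proof needs a global surface of section, of arbitrary genus, that is compatible with $\Rcal$. For \emph{generic} Reeb flows, sections were constructed in \cite{CM,CDHR}. Genericity is of no use here, since a perturbation may create the orbits that we want to find. We therefore construct the section for the given flow, as an auxiliary step.

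Several ideas in this step are borrowed. The duality between sections and invariant measures is due to Schwartzman and Fried \cite{Sch,Fried}. It was applied to Reeb flows in \cite{CDHR}, through the relation between action and linking \cite{BHS}. Comparing the variation of spectral invariants with that of the volume is Irie's method \cite{Irie}. Using volume asymptotics to control the linking with one orbit goes back to Hutchings \cite{Hut1}, and packing flow boxes with balls goes back to \cite{CGHR}.

\subsection{Brake orbits of Hamiltonian systems}
Let $Q$ be a surface, and let $H:T^*Q\to\R$ satisfy
\begin{equation}\label{eq:ham}
H(q,-p)=H(q,p),\qquad p\cdot\frac{\partial H}{\partial p}>0\ \text{ for }p\neq0,\qquad \lim_{|p|\to\infty}H(q,p)=+\infty .
\end{equation}
Set $V(q)=H(q,0)$. Natural Hamiltonians $H=\frac12|p|_q^2+V(q)$ are the main example. A \emph{brake orbit} is a nonconstant periodic solution along which $p$ vanishes at some instant. A \emph{regular well} of energy $E$ is a compact component $\overline\Omega$ of $\{V\le E\}$ that meets $V^{-1}(E)$, with $\dd V\ne0$ on $\partial\Omega=\overline\Omega\cap V^{-1}(E)$. Distinct brake orbits of energy $E$ stop at distinct points of $\partial\Omega$, so they have distinct images in $Q$.

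\begin{teo}\label{thm:well}
Let $H$ satisfy \eqref{eq:ham}, and let $\overline\Omega$ be a regular well of energy $E$. Then one of the following holds:
\begin{itemize}
\item[(a)] $\overline\Omega$ is a disk, it contains exactly two periodic solutions of energy $E$, and both are brake orbits;
\item[(b)] there is $c>0$ such that, for large $T$, each component of $\partial\Omega$ is reached by at least $cT^2$ geometrically distinct brake orbits of energy $E$ and period at most $T$.
\end{itemize}
\end{teo}

\subsection{The Seifert conjecture in dimension $2$}
Seifert \cite{Sei} conjectured that a well homeomorphic to an $m$-disk contains at least $m$ brake orbits. For natural Hamiltonians, the existence of two brake orbits is the subject of the paper \cite{GGP1} of Giamb\`o, Giannoni and Piccione, and the full conjecture is treated in their preprint \cite{GGP2}. Neither is used below.

The conjecture has a more general form, for star-shaped hypersurfaces of $\R^{2m}$ that are invariant under $(q,p)\mapsto(q,-p)$; see \cite{KKK,LX}. In this form, one brake orbit was found by Rabinowitz \cite{Rab}. There are $m$ of them under a pinching condition \cite{Szu}, and for convex centrally symmetric hypersurfaces \cite{LZZ,LZ}. Results under nondegeneracy and index conditions are in \cite{LX}. Applying Theorem~\ref{thm:main} to the form $\frac12(p\,\dd q-q\,\dd p)$ settles the case $m=2$.

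\begin{teo}\label{thm:star}
Every compact strictly star-shaped hypersurface of $\R^4$ that is invariant under $(q,p)\mapsto(q,-p)$ carries either exactly two or infinitely many brake orbits.
\end{teo}

\begin{rem}
Both the number two and the exponent two are optimal. The Hamiltonian $\frac12|p|^2+q_1^2+2q_2^2$ has exactly two brake orbits on each positive level. For $\frac12|p|^2+q_1^2+q_2^4$, the first oscillator has constant period, and the period of the second is strictly decreasing in its energy. On a fixed level, a pair of oscillation numbers thus determines at most two brake orbits, and there are $O(T^2)$ brake orbits of period at most $T$.
\end{rem}

\begin{rem}
Theorem~\ref{thm:main} proves \cite[Conjecture~A]{LX} for all real prequantization bundles over surfaces: in case (a) the base is a sphere, and the conjectured bound is $2$. It also applies to the geodesic flow of a closed Riemannian surface with a nontrivial isometric involution $\sigma$ that has a fixed point, taking $\Rcal(q,v)=(\sigma(q),-\dd\sigma(v))$. There, case (a) is excluded by \cite{Ban,Fra}. This removes the assumption of a Birkhoff annulus from the result of \cite{Kang} on symmetric closed geodesics.

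The method is three-dimensional. It proves nothing about Seifert's conjecture for $m\ge3$.
\end{rem}

\section{Main ideas of the proof}\label{sec:ideas}

\subsection{Presentation of the proof of Theorem \ref{thm:main}}
The argument has four steps.
\begin{itemize}
\item If there is no surface of section, some invariant measure $\mu$ is \emph{unlinked} with all periodic orbits (Section~\ref{sec:frame}).
\item We smooth $\mu$ into an exact $2$-form $\dd\beta$ whose kernel is nearly parallel to $X$ (Section~\ref{sec:smooth}). Passing from $\lambda$ to $\lambda+\varepsilon\beta$ increases the volume, but hardly changes the actions of short orbits. This contradicts the Weyl law (Section~\ref{sec:deform}).
\item On a symmetric section, an admissible arc without periodic points has pairwise disjoint iterates. Two of them bound a strip. Reflecting the strip in its sides covers the whole surface, and this leads to case (a).
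\item If an arc has periodic points of unbounded period, the Nielsen--Thurston classification gives quadratic growth. The last two steps are in Section~\ref{sec:surf}.
\end{itemize}

\subsection{Abstract spectral invariants}
We use the elementary spectral invariants $c_k(\lambda)>0$, $k\ge1$, of Hutchings \cite{Hut2}. They are defined for every contact form on $Y$, and are invariant under diffeomorphisms. The following properties are proved in \cite{Hut2}; the last two rest on \cite{CGHR}.
\begin{itemize}
\item[(S1)] $c_k(a\lambda)=a\,c_k(\lambda)$ for constants $a>0$, and $c_k(f\lambda)\ge c_k(\lambda)$ for functions $f\ge1$.
\item[(S2)] $c_k(\lambda)$ is a finite sum of periods of periodic orbits, repetitions being allowed.
\item[(S3)] $c_k(\lambda)^2/k\to2\int_Y\lambda\wedge\dd\lambda$ as $k\to\infty$.
\item[(S4)] A finite disjoint union $\Bcal$ of standard symplectic $4$-balls has capacities $c_k(\Bcal)$ with $c_k(\Bcal)^2/k\to4\Vol(\Bcal)$. If $\Bcal$ embeds symplectically in $\big(\left]0,1\right[\times Y,\dd(u\lambda)\big)$, then $c_k(\lambda)\ge c_k(\Bcal)$.
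\end{itemize}
Here $\Vol$ is the integral of half the square of the symplectic form. We also need a transversality statement, from \cite[\S5]{Irie}.
\begin{itemize}
\item[(S5)] A smooth family of contact forms $f_s\lambda$, $s\in[0,\varepsilon]$, has arbitrarily $C^\infty$-small perturbations $\tilde f_s\lambda$ that are nondegenerate for almost every $s$.
\end{itemize}

\begin{lem}\label{lem:var}
Let $\lambda_s=\lambda+s\beta$, $s\in[0,\varepsilon]$, be contact forms whose Reeb fields $R_s$ satisfy $\varepsilon|\beta(R_s)|\le\frac12$. Fix $k$ and $\Theta\ge0$. Assume that $\int_c\beta\le\Theta\int_c\lambda_s$ for all $s$ and all periodic orbits $c$ of $R_s$ of period at most $2c_k(\lambda)$. Then $c_k(\lambda_\varepsilon)\le e^{\Theta\varepsilon}c_k(\lambda)$.
\end{lem}

\begin{proof}
Gray's theorem gives an isotopy $g_s$ with $g_s^*\lambda_s=f_s\lambda$ and $\partial_s\log f_s=\beta(R_s)\circ g_s$. By (S1), $c_k(\lambda_s)\le e^{1/2}c_k(\lambda)$. Take $\tilde f_s$ as in (S5). The function $F(s)=c_k(\tilde f_s\lambda)$ is Lipschitz, by (S1).

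Let $s$ be a point of differentiability of $F$ at which $\tilde f_s\lambda$ is nondegenerate. Near $s$, the orbits of bounded period form finitely many smooth families. By (S2), $F'(s)$ is then a sum of terms $\int_c(\partial_s\tilde f_s)\lambda$, over orbits $c$ of total period $F(s)$. As $\tilde f\to f$, such orbits subconverge to orbits of the forms $f_s\lambda$, possibly multiply covered. Hence $F'\le(\Theta+o(1))F$ almost everywhere, uniformly in $s$. Integrate, and let $\tilde f\to f$.
\end{proof}

\section{The framework}\label{sec:frame}

Set $\vol=\lambda\wedge\dd\lambda$ and $\Vcal=\int_Y\vol$, and orient $Y$ by $\vol$. Fix a Riemannian metric with $|X|=1$. The periods of $X$ have a lower bound $T_{\min}>0$. The letter $C$ will denote constants that depend only on $(Y,\lambda)$ and on auxiliary data fixed once and for all. In particular, \emph{$C$ never depends on a periodic orbit, or on the parameter $\delta$ introduced below}.

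\subsection{Blow-ups}
Along each periodic orbit $\gamma$, choose an orthonormal normal frame that rotates at rate at most $\pi/T_{\min}$ relative to parallel transport. The normal exponential map gives positively oriented coordinates $(t,z)\in\R/T_\gamma\Z\times\mathbb C$ near $\gamma$. Write $z=|z|e^{2\pi i\vartheta}$. In some neighborhood of $\gamma$,
\begin{equation}\label{eq:angle}
|\dd\vartheta|\le C/|z|,\qquad |\dd\vartheta(X)|\le C .
\end{equation}
The second bound holds because, as $z\to0$, $\dd\vartheta(X)$ tends to the angular velocity of the linearized flow.

For a finite union $L$ of periodic orbits, let $Y_L$ be the compact manifold obtained by replacing each $\gamma\subset L$ with the torus $\{(t,\vartheta)\}$ of its normal directions. The flow lifts smoothly to $Y_L$. On each boundary torus $\dd t(X)=1$, so the flow there is the suspension of a circle diffeomorphism. Consequently, the time averages of $\dd\vartheta(X)$ on the torus converge uniformly to a constant $\rot(\gamma)$, and $|\rot(\gamma)|\le C$.

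\subsection{Unlinked measures}
Let $\mu$ be a finite invariant measure on $Y$, and $\omega$ a closed $1$-form on $Y_L$. Choose an invariant lift $\tilde\mu$ of $\mu$ to $Y_L$, and set
\[\langle\omega,\mu\rangle=\int_{Y_L}\omega(X)\,\dd\tilde\mu .\]
This number does not change if we add an exact form to $\omega$, or if we enlarge $L$. It does not depend on the lift. Indeed, near the torus over $\gamma$ the form $\omega$ is cohomologous to some $n\,\dd\vartheta+c\,\dd t$, whose mean is $n\,\rot(\gamma)+c$ for every invariant probability measure on the torus. Since limits of lifts are lifts, $\langle\omega,\mu\rangle$ is weakly continuous in $\mu$.

\begin{defin}
An invariant probability measure $\mu$ is \emph{unlinked} if $\langle\omega,\mu\rangle=0$ for every $L$, possibly empty, and every closed $1$-form $\omega$ on $Y_L$.
\end{defin}

The next statement will be proved in Section~\ref{sec:deform}.

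\begin{prop}\label{prop:key}
There are no unlinked measures.
\end{prop}

\begin{cor}\label{cor:section}
Any finite set of periodic orbits is contained in an $\Rcal$-invariant finite union $L$ of periodic orbits with the following property. There is a smooth map $\theta:Y_L\to\R/\Z$ with connected fibers, such that $\dd\theta(X)>0$ and $\theta\circ\Rcal=-\theta$.
\end{cor}

\begin{proof}
The invariant probability measures on $Y$ form a compact convex set. By Proposition~\ref{prop:key} and compactness, there are closed forms $\omega_1,\dots,\omega_n$ on a single $Y_L$ such that the vector $(\langle\omega_i,\mu\rangle)_i\in\R^n$ never vanishes. These vectors form a compact convex set. Hence some linear combination $\omega$ has $\langle\omega,\mu\rangle>0$ for all $\mu$. Enlarge $L$ so that it is $\Rcal$-invariant and contains the given orbits.

Now $\omega(X)$ has positive mean for every invariant probability measure on $Y_L$. Its time averages over a long interval $[0,\tau]$ are therefore positive everywhere. Replacing $\omega$ with $\tau^{-1}\int_0^\tau(\varphi^t)^*\omega\,\dd t$, we obtain $\omega(X)>0$. After a small perturbation, the class of $\omega$ is rational.

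The form $\omega-\Rcal^*\omega$ is positive on $X$, and $\Rcal$ changes its sign. A positive multiple of it has primitive integral class. This multiple is $\dd\theta$, for a fibration $\theta$ with connected fibers. Finally, $\theta\circ\Rcal+\theta$ is constant, and we add a constant to $\theta$ to make it zero.
\end{proof}

\section{Smoothing an unlinked measure}\label{sec:smooth}

\begin{prop}\label{prop:smooth}
Let $\mu$ be unlinked. There is a constant $C_0$ such that, for every $\delta\in\left]0,1\right[$, one can find a smooth function $b$ and a sequence of smooth $1$-forms $\beta_j$ with these properties:
\begin{enumerate}
\item\label{i1} $\dd\beta_j=i_{W_j}\vol$ and $W_j=\varrho_j(X+e_j)$, where $\varrho_j\ge0$ is smooth and the vector fields $e_j$ (not necessarily continuous) tend uniformly to $0$;
\item\label{i2} $|\beta_j(X)-b|\le C_0\delta$ and $|\beta_j(X+e_j)-b|\le C_0\delta$ on $Y$;
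\item\label{i3} $\sup_j\int_Y|\beta_j|\,\vol<\infty$;
\item\label{i4} $\int_Yb\,\vol\ge\frac12$;
\item\label{i5} $\big|\int_\gamma b\,\dd t\big|\le C_0\delta\,T_\gamma$ for every periodic orbit $\gamma$.
\end{enumerate}
\end{prop}

The proof occupies this section. Let $\gamma_1,\dots,\gamma_l$ be the periodic orbits with $\mu(\gamma_i)>\delta$, which we call \emph{heavy}. Let $\mu'$ be the restriction of $\mu$ to their complement. We smooth the two parts of $\mu$ in different ways. Constants that may depend on $\delta$ are written $C_\delta$.

\subsection{The light part}
Fix finitely many flow boxes $\left]-\tau,\tau\right[\times D$, with $X=\partial_t$ and coordinates that extend beyond their closures, such that every ball of some fixed radius lies in one of them. In each box $\mu'=\dd t\otimes m$, for a measure $m$ on $D$. Nonperiodic orbits have measure zero, and periodic ones have $\mu'$-measure at most $\delta$. So the atoms of $m$ have mass at most $C\delta$.

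For $x\in Y$, use a box that contains the ball of that fixed radius around $x$. Let $d$ denote the distance in $D$ from the projection of $x$, and put $m_x(s)=m\{d\le s\}$. By compactness,
\begin{equation}\label{eq:mass}
m_x(s)\le C\delta\qquad\text{for all $x$ and all $s$ small enough, depending on $\delta$.}
\end{equation}

Since $Y$ is orientable, it has a global frame $E_1,E_2,E_3$. For $v\in\R^3$, let $E_v=\sum v_iE_i$, and let $\psi_v$ be the time-one map of $E_v$. Fix a smooth probability density $K$ supported in the unit ball of $\R^3$. For small $s>0$, define a vector field $W'_s$ by requiring
\begin{equation}\label{eq:Ws}
\int_Y\alpha(W'_s)\,\vol=\iint K(v)\,(\psi_{sv}^*\alpha)(X)\,\dd v\,\dd\mu'
\end{equation}
for all $1$-forms $\alpha$. For $y$ near $x$, let $v=v(y,x)$ be the small solution of $\psi_v(y)=x$. A change of variables gives
\[W'_s(x)=s^{-3}\int K(v/s)\,\mathcal J(y,x)\,\dd\psi_v\big(X(y)\big)\,\dd\mu'(y),\]
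where $\mathcal J>0$ is a smooth Jacobian. Thus $W'_s$ is smooth. Since $\dd\psi_v(X(y))=X(x)+O(|v|)$, we have
\begin{equation}\label{eq:align}
W'_s=\varrho'_s(X+e'_s),\qquad \varrho'_s\ge0\text{ smooth},\qquad |e'_s|\le Cs .
\end{equation}
By invariance of $\mu'$, \eqref{eq:Ws} vanishes when $\alpha$ is exact. So $i_{W'_s}\vol$ is closed.

Differentiate \eqref{eq:Ws} in $s$, using Cartan's formula. The exact term drops out, again by invariance. The remaining term is $\int\dd\alpha\wedge a_s=\int\alpha\wedge\dd a_s$, where $a_s$ is the $1$-form
\[a_s(x)=s^{-4}\int K(v/s)\,\mathcal J(y,x)\;\vol\Big(E_v(x),\,\dd\psi_v\big(X(y)\big),\,\cdot\,\Big)\,\dd\mu'(y).\]
Hence, for a small $s_0>0$ and $s<s_0$,
\begin{equation}\label{eq:As}
i_{W'_s}\vol=i_{W'_{s_0}}\vol+\dd A_s,\qquad A_s=-\int_s^{s_0}a_\sigma\,\dd\sigma .
\end{equation}

\begin{lem}\label{lem:A}
If $s_0$ is small enough, then for all $s<s_0$
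\[|A_s(X)|\le C\delta,\qquad s|A_s|\le C\delta,\qquad\int_Y|A_s|\,\vol\le C.\]
Moreover, for each fixed $q\in\left]0,1\right]$, the supremum of $r|A_{qr}|$ over the $r$-neighborhood of the heavy orbits tends to $0$ as $r\to0$.
\end{lem}

\begin{proof}
The formula for $a_\sigma$ gives $|a_\sigma(x)|\le C\sigma^{-3}\mu'(B(x,C\sigma))\le C\sigma^{-2}m_x(C\sigma)$. The first of these inequalities gives $\int|a_\sigma|\,\vol\le C$. With \eqref{eq:mass}, the second and third estimates follow.

Evaluate $a_\sigma(x)$ on $X(x)$. In the determinant we may replace $\dd\psi_v(X(y))$ with $\dd\psi_v(X(y))-X(x)=O(\sigma)$, and $E_v(x)$ with its component transverse to $X$. In the coordinates of the flow box, $E_v(x)=x-y+O(\sigma^2)$, so this component is $O(d+\sigma^2)$. Therefore
\[|a_\sigma(X)(x)|\le C\sigma^{-2}\int_{\{d\le C\sigma\}}(d+\sigma^2)\,\dd m .\]
Integrate in $\sigma$ first. Since $d\int_{d/C}^\infty\sigma^{-2}\dd\sigma=C$, we get $|A_s(X)(x)|\le Cm_x(Cs_0)\le C\delta$.

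Finally, let $\varpi(\sigma)$ be the supremum of $m_x(C\sigma)$ over the points $x$ within distance $\sigma/q$ of the heavy orbits. These orbits have $\mu'$-measure zero, so $\varpi(\sigma)\to0$ as $\sigma\to0$. In their $r$-neighborhood,
\[r|A_{qr}|\le\frac Cq\int_1^{s_0/qr}\varpi(qru)\,u^{-2}\,\dd u,\]
which tends to $0$ by dominated convergence.
\end{proof}

\subsection{The heavy orbits}
On the torus over $\gamma_i$, consider the closed form
\[\kappa_i=\frac1{\tau_i}\int_0^{\tau_i}(\varphi^{t'})^*\dd\vartheta\;\dd t'-\rot(\gamma_i)\,\dd t .\]
It is cohomologous to $\dd\vartheta-\rot(\gamma_i)\,\dd t$, and $\kappa_i(\partial_\vartheta)>0$. For large $\tau_i$ we have $|\kappa_i(X)|\le\delta$. Extend $\kappa_i$ independently of $|z|$. If $r_0$ is small, the tubes $\{|z|\le r_0\}$ around the heavy orbits are disjoint, and in them
\begin{equation}\label{eq:kappa}
|\kappa_i(X)|\le2\delta,\qquad|\kappa_i|\le C_\delta/|z| .
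\end{equation}

Fix a smooth nondecreasing function $h$, equal to $0$ on $[0,\frac12]$ and to $1$ on $\left[1,\infty\right[$. Put $h_r=h(|z|/r)$ and $w_i=\mu(\gamma_i)/T_{\gamma_i}\le C$. For $r\le r_0$, define a smooth closed $2$-form on $Y$ by
\[\Xi_{i,r}=w_i\,\dd h_r\wedge\kappa_i=i_{W_{i,r}}\vol .\]
Its kernel contains $\partial_t-\big(\kappa_i(\partial_t)/\kappa_i(\partial_\vartheta)\big)\partial_\vartheta$. On the support of $\Xi_{i,r}$, write this vector field as $X+e_{i,r}$. Then
\begin{equation}\label{eq:tube}
W_{i,r}=\varrho_{i,r}(X+e_{i,r}),\qquad\varrho_{i,r}\ge0,\qquad|e_{i,r}|\le C_\delta r,\qquad\kappa_i(X+e_{i,r})=0 .
\end{equation}

Let $\omega$ be a closed form on some $Y_L$, and assume that the tube of radius $r$ meets no orbit of $L$ other than $\gamma_i$. In the tube, $\omega$ is cohomologous to $n\kappa_i+c\,\dd t$, and $\kappa_i(X)$ has mean zero on the torus. Hence
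\begin{equation}\label{eq:pairtube}
\int_Y\omega\wedge\Xi_{i,r}=c\,\mu(\gamma_i)=\langle\omega,\mu|_{\gamma_i}\rangle .
\end{equation}

\subsection{Construction of $b$ and $\beta_j$}
Consider the closed form $\Xi=i_{W'_{s_0}}\vol+\sum_i\Xi_{i,r_0}$. If $\omega$ is a closed $1$-form on $Y$, then $\psi_{s_0v}^*\omega-\omega$ is exact. So \eqref{eq:Ws} and \eqref{eq:pairtube} give $\int\omega\wedge\Xi=\langle\omega,\mu\rangle=0$. By Poincar\'e duality, $\Xi=\dd\beta_*$ for a smooth form $\beta_*$. Put $b=\beta_*(X)$. Then
\[\int_Yb\,\vol=\int_Y\beta_*\wedge\dd\lambda=\int_Y\lambda\wedge\Xi ,\]
and the last integral tends to $\int\lambda(X)\,\dd\mu=1$ as $s_0,r_0\to0$. We fix $s_0$ and $r_0$ so small that \eqref{i4} holds.

For $q\in\left]0,1\right]$ and small $r$, set
\[\beta^r=\beta_*+A_{qr}+\sum_iw_i(h_r-h_{r_0})\kappa_i .\]
The $i$-th term of the sum is smooth, and is supported in $\{r/2\le|z|\le r_0\}$. By \eqref{eq:As},
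\[\dd\beta^r=i_{W^r}\vol,\qquad W^r=W'_{qr}+\sum_iW_{i,r}.\]
We will take $\beta_j=\beta^{r_j}$, with $r_j\to0$.

By \eqref{eq:align} and \eqref{eq:tube}, property \eqref{i1} holds, with $e_j$ a convex combination of $e'_{qr}$ and of those $e_{i,r}$ that are defined at the given point. Property \eqref{i3} follows from Lemma~\ref{lem:A} and \eqref{eq:kappa}. By convexity, it suffices to check \eqref{i2} on the vectors $X$, $X+e'_{qr}$ and $X+e_{i,r}$. We examine the three parts of $\beta^r$.
\begin{itemize}
\item On each of these vectors, $\beta_*$ takes the value $b+o(1)$ as $r\to0$.
\item By Lemma~\ref{lem:A}, $|A_{qr}(X)|\le C\delta$, $|A_{qr}(e'_{qr})|\le C\delta$ and $A_{qr}(e_{i,r})=o(1)$.
\item The sum is at most $C\delta$ in absolute value on $X$, it vanishes on $X+e_{i,r}$, and it is at most $C_\delta q$ in absolute value on $e'_{qr}$.
\end{itemize}
We fix $q$ so that $C_\delta q\le\delta$. Then \eqref{i2} holds for all small $r$.

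\subsection{The integrals of $b$ over periodic orbits}
Consider real numbers $n_\gamma$, only finitely many of them nonzero, with $\sum n_\gamma[\gamma]=0$ in $H_1(Y;\R)$. We claim that
\begin{equation}\label{eq:null}
\Big|\sum n_\gamma\int_\gamma b\,\dd t\Big|\le C\delta\sum|n_\gamma|T_\gamma .
\end{equation}

Let $L$ consist of the heavy orbits and of the orbits with $n_\gamma\ne0$. The exact sequence of the pair $(Y,Y\setminus L)$ gives a closed form $\omega$ on $Y_L$ that equals $n_\gamma\,\dd\vartheta+c_\gamma\,\dd t$ near each boundary torus. By Stokes' theorem, \eqref{eq:pairtube} and $\langle\omega,\mu\rangle=0$, we have for small $r$
\begin{equation}\label{eq:stokes}
\Big|\sum n_\gamma\int_\gamma\beta^r\Big|=\Big|\int_Y\omega\wedge\dd\beta^r\Big|=\Big|\int_YF_{qr}\,\dd\mu'-\langle\omega,\mu'\rangle\Big| ,
\end{equation}
where $F_s(y)=\int K(v)(\psi_{sv}^*\omega)(X)(y)\,\dd v$.

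For $y\notin L$, $F_s(y)\to\omega(X)(y)$ as $s\to0$. For $y$ near an orbit $\gamma\subset L$ and $s$ small, \eqref{eq:angle} gives
\[\int K(v)\,\big|(\psi_{sv}^*\dd\vartheta)(X)(y)\big|\,\dd v\le C+C\int K(v)\,\frac{s}{\dist(\psi_{sv}(y),\gamma)}\,\dd v\le C .\]
The last inequality holds because $1/|z|$ has integral $O(s^2)$ over any ball of radius $Cs$. So the functions $F_s$ are uniformly bounded, and $|F_s-c_\gamma|\le C|n_\gamma|+o(1)$ on $\gamma$.

On the other hand, $\langle\omega,\mu'|_\gamma\rangle=\mu'(\gamma)\big(n_\gamma\rot(\gamma)+c_\gamma\big)$. By dominated convergence, the upper limit of \eqref{eq:stokes} as $r\to0$ is at most
\[C\sum\mu'(\gamma)|n_\gamma|\le C\delta\sum|n_\gamma|\le C\delta\sum|n_\gamma|T_\gamma .\]
Since $|\beta^r(X)-b|\le C\delta$, this proves \eqref{eq:null}.

Give the vector space freely generated by the periodic orbits the norm $\sum|n_\gamma|T_\gamma$. By \eqref{eq:null}, the functional $\gamma\mapsto\int_\gamma\beta_*$ has norm at most $C\delta$ on the subspace of null-homologous combinations. Extend its restriction to the whole space with the same norm, by the Hahn--Banach theorem. The difference of the two functionals factors through homology, so it is given by a closed $1$-form on $Y$. Subtract this form from $\beta_*$, and hence from every $\beta^r$, and change $b=\beta_*(X)$ accordingly. This preserves \eqref{i1}--\eqref{i4} for small $r$, and gives \eqref{i5}. Proposition~\ref{prop:smooth} is proved.\qed

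\section{Deformation lemmas}\label{sec:deform}

Assume that there is an unlinked measure, and take $\delta$, $b$, $\beta_j$ as in Proposition~\ref{prop:smooth}. Choose $\varepsilon\in\left]0,1\right]$ with $\varepsilon(\max|b|+C_0\delta)\le\frac14$. For $s\in[0,\varepsilon]$, put
\[\lambda_{j,s}=\lambda+s\beta_j,\qquad X_{j,s}=\frac{X+sW_j}{1+s\varrho_j}.\]
The field $X_{j,s}$ is a convex combination of $X$ and $X+e_j$. So it tends uniformly to $X$ as $j\to\infty$, and
\begin{equation}\label{eq:speed}
|\beta_j(X_{j,s})-b|\le C_0\delta,\qquad|\lambda_{j,s}(X_{j,s})-1-sb|\le C_0\delta s+o(1).
\end{equation}
Moreover, $\dd\lambda_{j,s}=i_{X+sW_j}\vol$. For large $j$ we have $\lambda_{j,s}(X_{j,s})\ge\frac12$. Hence $\lambda_{j,s}$ is a contact form, with Reeb field $X_{j,s}/\lambda_{j,s}(X_{j,s})$.

\begin{lem}[Upper bound]\label{lem:upper}
For each $k$ and all $j$ large enough, depending on $k$,
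\[c_k(\lambda_{j,\varepsilon})\le e^{6C_0\delta\varepsilon}c_k(\lambda).\]
\end{lem}

\begin{proof}
We check the assumptions of Lemma~\ref{lem:var}, with $\Theta=6C_0\delta$. The bound on $\beta_j(R_s)$ follows from \eqref{eq:speed} and the choice of $\varepsilon$.

Let $c$ be a periodic orbit of $X_{j,s}$, with period $\tau$ for this field and with $\int_c\lambda_{j,s}\le2c_k(\lambda)$. Then $\tau\le2\int_c\lambda_{j,s}\le4c_k(\lambda)$. Also, $\tau$ is bounded away from $0$, since $X_{j,s}$ is close to $X$. As $j\to\infty$, any sequence of such orbits subconverges to a periodic orbit of $X$, possibly multiply covered. By \eqref{eq:speed} and property \eqref{i5}, for large $j$ all these orbits satisfy
\[\int_c\beta_j\le3C_0\delta\,\tau\le6C_0\delta\int_c\lambda_{j,s}.\qedhere\]
\end{proof}

The opposite estimate must be uniform in $j$, so (S3) is not enough for it.

\begin{lem}[Lower bound]\label{lem:lower}
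There is a finite disjoint union of balls $\Bcal$, independent of $j$, that embeds symplectically in $\big(\left]0,1\right[\times Y,\dd(u\lambda_{j,\varepsilon})\big)$ for all large $j$, and such that
\[2\Vol(\Bcal)\ge\Vcal+\tfrac12\varepsilon-2C_0\delta\varepsilon\Vcal .\]
\end{lem}

\begin{proof}
Write $\lambda_j=\lambda_{j,\varepsilon}$, and fix a small $\zeta>0$. Use local coordinates $(t,x,y)$ in which $X=\partial_t$ and $\dd\lambda=\dd x\wedge\dd y$. Fill $Y$, up to a set of volume $\zeta$, with finitely many disjoint closed coordinate cubes, on each of which $b$ oscillates by at most $\zeta$. Consider one cube $[0,\ell]^3$, and let $\bar b$ be the mean of $b$ on it.

\smallskip
\emph{Step 1: choice of flow boxes.} By property \eqref{i3}, the integral of $|\lambda_j|$ over the cube is bounded independently of $j$. Let $\eta\in\left]0,\zeta\ell\right[$. By Fubini's theorem, for each $j$ there are a level $t_0\in[0,\zeta\ell]$ and a square grid of mesh $\eta$ in $\{t=t_0\}$ such that
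\[\sum_D\int_{\partial D}|\lambda_j|\le C_1/\eta .\]
The sum is over the squares $D$ of the grid, and $C_1$ depends neither on $j$ nor on $\eta$. The squares with $\int_{\partial D}|\lambda_j|>\zeta\ell$ have total area at most $C_1\eta/(\zeta\ell)$. Fix $\eta$ so that this is at most $\zeta\ell^2$. Discard these squares, and also those within distance $\zeta\ell$ of the lateral boundary of the cube. At least $(1-C\zeta)\ell^2/\eta^2$ squares remain.

Let $j$ be large, and let $D$ be a remaining square. By \eqref{i1}, $\dd\lambda_j\ge\dd x\wedge\dd y$ on $D$. By \eqref{eq:speed}, the Reeb trajectories of $\lambda_j$ that start on $D$ stay in the cube, with $t$ increasing, for a time at least
\[T_*=(1+\varepsilon\bar b-C_0\delta\varepsilon-C\zeta)\,\ell .\]
Trajectories that start at distinct points are disjoint during this time.

\smallskip
\emph{Step 2: a Liouville form on $D$.} The number $a=\int_{\partial D}\lambda_j$ satisfies $\eta^2\le a\le\zeta\ell$. There is a function $g$ on $\partial D$, with $|g|\le2\zeta\ell$, such that $\lambda_j+\dd g$ is $a/(4\eta)$ times arclength along the oriented boundary. Extend $g$ smoothly to $D$: add the linear interpolations between the two pairs of opposite sides, and subtract the bilinear interpolation of the values at the corners. Then $|g|\le6\zeta\ell$.

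The form $\lambda'=\lambda_j|_D+\dd g$ is positive on each side of $D$. So its Liouville field $Z$ points outward across each side, and the flow $Z^\sigma$ maps $D$ into itself for $\sigma\le0$.

\smallskip
\emph{Step 3: polydisks.} Let $\Phi(\tau,z)$ be the image of $z\in D$ under the Reeb flow of $\lambda_j$ at time $\tau+g(z)$, where $6\zeta\ell<\tau<T_*-6\zeta\ell$. Then $\Phi^*\lambda_j=\dd\tau+\lambda'$. For $0<u_0<u<u_1\le1$, the embedding
\[(u,\tau,z)\longmapsto\Big(u,\Phi\big(\tau,Z^{\log(u_0/u)}(z)\big)\Big)\]
pulls $u\lambda_j$ back to $u\,\dd\tau+u_0\lambda'$, because $\lambda'(Z)=0$. Thus the part of the symplectization with $u_0<u<u_1$ contains a product of two open disks, of areas $(u_1-u_0)(T_*-12\zeta\ell)$ and $u_0\eta^2$.

Apply this to the intervals of a fine partition of $[0,1]$, to the remaining squares, and to all the cubes. We obtain disjoint polydisks, whose number and sizes can be taken independent of $j$. Their total volume is at least
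\[\frac12\int_Y(1+\varepsilon b-C_0\delta\varepsilon)\,\vol-C\zeta .\]
Fill them with finitely many disjoint balls, up to a volume $\zeta$. The lemma follows from \eqref{i4}, if $\zeta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
For each $k$, choose $j$ so large that both lemmas apply. With (S4), they give $c_k(\Bcal)\le e^{6C_0\delta\varepsilon}c_k(\lambda)$. Square, divide by $2k$ and let $k\to\infty$. If $12C_0\delta\le1$, then (S3) and (S4) yield
\[\Vcal+\tfrac12\varepsilon-2C_0\delta\varepsilon\Vcal\le e^{12C_0\delta\varepsilon}\,\Vcal\le(1+24C_0\delta\varepsilon)\Vcal .\]
Hence $1\le52C_0\Vcal\delta$. Since $C_0$ does not depend on $\delta$, this is false for small $\delta$.
\end{proof}

\section{Reversible maps of surfaces}\label{sec:surf}

In this section, $S$ is the interior of a compact connected surface with nonempty boundary, and it carries an area form of finite total area. We are given a diffeomorphism $f$ that preserves this form, and a smooth involution $\rho$ that changes its sign, with $\rho f\rho=f^{-1}$.

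Let $a$ be a component of $\Fix(\rho)$. It is a properly embedded line or circle, whose two sides are exchanged by $\rho$. Put $a_k=f^k(a)$. We call $\rho_k=f^k\rho f^{-k}$ the \emph{reflection in $a_k$}. It satisfies $\rho_k(a_l)=a_{2k-l}$. A point of $a\cap a_k$ is fixed by $f^{2k}$. Intersecting these curves is the classical method of symmetry lines; see \cite{Kang}.

\subsection{A curve with disjoint iterates}

\begin{lem}\label{lem:tile}
If $a$ contains no periodic point of $f$, then $a$ is a line, and every end of $S$ is an end of one of the lines $a_k$.
\end{lem}

\begin{proof}
The curves $a_k$ are pairwise disjoint. None of them separates $S$. Indeed, if $a$ did, then $\rho$ would exchange the two components, so that $a$ and $a_1$ would both bisect the area. This is impossible for disjoint curves.

Cut $S$ along $a_1,\dots,a_N$. Each resulting region $U$ has a number $n(U)\ge2$ of sides, and $\sum n(U)=2N$. Suppose that no region is homeomorphic to $a\times[0,1]$. If $a$ is a line, then $\chi(U)\le n(U)/3$ and $\chi(S)=\sum\chi(U)-N$. If $a$ is a circle, then $\chi(U)\le-n(U)/3$ and $\chi(S)=\sum\chi(U)$. In both cases $\chi(S)\le-N/3$, which is false for large $N$. So some region $B_0$ is homeomorphic to $a\times[0,1]$.

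We claim that $S$ is covered by finitely many copies of $B_0$, each bounded by curves $a_k$. If the two sides of $B_0$ lie on the same curve, then $B_0$ itself covers $S$. Otherwise $B_0$ is a closed subset of $S$, bounded by $w_0=a_j$ and $w_1=a_k$, with $j\neq k$.

Put $w_i=a_{j+i(k-j)}$ for $i\in\Z$. Define the \emph{tiles} $B_i$ by requiring that the reflection in $w_i$ exchange $B_{i-1}$ and $B_i$. The frontier of $B_i$ consists of the \emph{walls} $w_i$ and $w_{i+1}$, and $B_{i-1}\cup B_i$ is a neighborhood of $w_i$. All tiles have the same positive area, so the interiors of two of them overlap. By symmetry, whether $B_i$ and $B_l$ overlap depends only on $|i-l|$. Let $n\ge1$ be minimal such that $B_0$ and $B_n$ overlap.

Some wall of $B_n$ meets the interior of $B_0$. Otherwise $B_0\subset B_n$ by connectedness, and then $B_0=B_n$ by equality of the areas, although their frontiers differ. This wall is disjoint from $w_0$ and $w_1$, so it lies entirely in the interior of $B_0$. It cannot be $w_n$. This is clear for $n=1$, and for $n\ge2$ the tile $B_{n-1}$ would overlap $B_0$. So $w_{n+1}$ lies in the interior of $B_0$. In the same way, $w_0$ lies in the interior of $B_n$.

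Therefore the closed set $B_0\cup\dots\cup B_n$ is a neighborhood of each of $w_0,\dots,w_{n+1}$. It is then open, and equal to $S$. This proves the claim.

Since $S$ is not compact, $a$ is a line. Each end of $S$ is an end of one of the finitely many strips, and hence of its sides.
\end{proof}

\subsection{A curve with unbounded periods}
We use the Nielsen--Thurston classification in the following form \cite{BLM,FM,Iva}. An orientation-preserving mapping class $F$ of a punctured hyperbolic surface has a \emph{canonical reduction system} $\Ccal$ of disjoint simple closed curves. This system is the same for $F^{-1}$, and is natural under conjugation. It is disjoint from every curve with finite $F$-orbit. Some power $F^m$ preserves each curve of $\Ccal$ and its sides, and is either the identity or pseudo-Anosov on each complementary \emph{piece}. Along a curve of $\Ccal$ with identity pieces on both sides, $F^m$ is a nonzero power of the Dehn twist. If a curve meets a pseudo-Anosov piece essentially, then its geometric intersection number with its image under $F^{mk}$ grows exponentially in $k$.

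The statements on curves also apply to arcs that join two distinct punctures. To see this, pass to the boundary of a regular neighborhood of the arc and its two punctures.

\begin{lem}\label{lem:growth}
Assume that $a$ contains periodic points of arbitrarily large least period. Then there is $c>0$ such that, for large $n$, $a$ contains at least $cn^2$ periodic points of period at most $n$.
\end{lem}

\begin{proof}
We may assume that, for each $n$, these points are finite in number. Let $g$ be the genus of $S$. Choose $4g+7$ periodic points on $a$ with pairwise distinct least periods, and a compact arc $J\subset a$ that contains them and ends at two of them. Their $f$-orbits are $\rho$-invariant. Remove these orbits from $S$, to obtain a surface $S'$, and give $S'$ a complete hyperbolic metric of finite area. Let $F$ be the mapping class of $f$ on $S'$. The new punctures cut $J$ into arcs, each of which joins two distinct punctures.

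\smallskip
\emph{Step 1: the isotopy class of one of these arcs has infinite $F$-orbit.} Otherwise, each arc is isotopic into a piece on which $F^m$ is the identity. Consecutive arcs share a puncture, so the piece is the same for all of them. Let $F^e$ be the first return of $F$ to this piece. It has finite order there. By Nielsen's theorem \cite{FM}, it is represented by a homeomorphism of finite order of the closed surface, of genus at most $g$, obtained by filling the ends of the piece.

A chosen point of $f$-period $k$ has period $k/e$ under this homeomorphism. So there are $4g+7$ distinct periods. This is impossible. On the sphere, an orientation-preserving homeomorphism of finite order has at most two distinct periods. On the torus, it has a single period or order at most $6$. In higher genus, its order is at most $4g+2$ \cite{FM}.

\smallskip
Let $a'\subset a$ be an arc as in Step 1. If $a'$ meets a pseudo-Anosov piece essentially, then the number of points of $a'\cap f^{mk}(a')$ grows exponentially in $k$. These points are fixed by $f^{2mk}$, and the lemma follows.

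Otherwise, since its orbit is infinite, $a'$ crosses essentially a curve $c\in\Ccal$ that has identity pieces on both sides. We take $c$ to be a geodesic.

\smallskip
\emph{Step 2: lifts.} In the universal cover, choose a lift $\tilde a$ of $a'$ and a lift $\tilde c$ of $c$ whose endpoints at infinity are linked. Let $\tau$ generate the stabilizer of $\tilde c$ in the deck group. Let $\tilde\rho$ be the lift of $\rho$ that fixes $\tilde a$ pointwise. On the circle at infinity, $\tilde\rho$ is an orientation-reversing involution that fixes the endpoints of $\tilde a$.

Since $\rho$ conjugates $F$ to $F^{-1}$, it preserves $\Ccal$ up to isotopy. So the endpoints of $\tilde c$ and their images under $\tilde\rho$ are not linked. The two endpoints lie on opposite sides of $\tilde a$, and this forces $\tilde\rho$ to exchange them. Hence $\tilde\rho\tau\tilde\rho=\tau^{-1}$.

The endpoints of $\tilde c$ divide the circle at infinity into two open intervals $I_+$ and $I_-$, on which $\tau$ acts as a translation. Since $F^m$ is a nontrivial twist along $c$, there is a lift $\tilde f$ of $f^m$ that commutes with $\tau$ and whose translation numbers, relative to $\tau$, are $0$ on $I_+$ and an integer $\nu\ne0$ on $I_-$. Replacing $\tau$ with its inverse if necessary, we assume $\nu\geq1$.

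The map $\tilde\rho\tilde f\tilde\rho$ is a lift of $f^{-m}$ that fixes the endpoints of $\tilde c$. So it equals $\tilde f^{-1}\tau^l$ for some $l$. Conjugating again by $\tilde\rho$ gives $\tilde f=\tilde f\tau^{-2l}$, and so $l=0$.

\smallskip
\emph{Step 3: counting.} Let $j/k\in\left]0,1\right[$ be a reduced fraction, and put $G=\tau^{-j}\tilde f^k$. Then $G$ moves all points of $I_+$ in the direction of $\tau^{-1}$, and all points of $I_-$ in the direction of $\tau$. The line $\tilde a$ has one endpoint in each of these intervals. So the endpoints of $\tilde a$ and $G(\tilde a)$ are linked, and there is $\tilde p\in\tilde a$ with $G(\tilde p)\in\tilde a$. Since $\tilde\rho G\tilde\rho=G^{-1}$, we get $G(\tilde p)=G^{-1}(\tilde p)$, that is,
\[\tilde f^{2k}(\tilde p)=\tau^{2j}(\tilde p).\]
As $\tau$ acts freely, the point $\tilde p$ determines $j/k$. Moreover, $\tilde a$ projects injectively onto $a'$. Thus distinct fractions give distinct periodic points on $a$, of period at most $2mk$. The number of reduced fractions in $\left]0,1\right[$ with $2mk\le n$ grows like $n^2$.
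\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We first describe how an admissible arc $I$ is placed on a surface. Take $L$ and $\theta$ as in Corollary~\ref{cor:section}, with $L$ containing the orbits through the frontier of $I$. Let $a$ be a component of $I\setminus L$. It is a component of $\Lambda\setminus L$, and it is itself admissible.

On $\Lambda\setminus L$ we have $\theta=-\theta$. So, after adding $\frac12$ to $\theta$ if necessary, $a$ lies in $S=\theta^{-1}(0)\setminus\partial Y_L$. The surface $S$ is connected, and $\dd\lambda$ is an area form on it. The total area is finite, since $\dd\lambda$ pulls back to a smooth form on $Y_L$. By Stokes' theorem, $S$ is not closed. Since $\dd\theta(X)>0$ on $\partial Y_L$, every orbit of $L$ gives at least one end of $S$.

Let $f$ be the first return map of $S$, and let $\rho=\Rcal|_S$. These data satisfy the assumptions of Section~\ref{sec:surf}. The return time is bounded above and below by positive constants.

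\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that some admissible arc $I$ contains no periodic point. Let $\gamma$ be any periodic orbit, and include it in $L$. Here $a=I$. By Lemma~\ref{lem:tile}, an end of $S$ over $\gamma$ is an end of some $f^k(a)$. The return map preserves each boundary torus, so $\gamma$ passes through an endpoint of $I$. Thus there are at most two periodic orbits, and they are symmetric. Every Reeb flow on a closed $3$-manifold has at least two periodic orbits \cite{CGH}. This is case (a).

Suppose now that every admissible arc contains a periodic point. Removing such a point leaves one or two admissible arcs. Hence every admissible arc contains infinitely many periodic points. Given $I$, apply this to the arc $a\subset I$ chosen above. If the periods of these points are bounded, then $N_I(T)=+\infty$ for large $T$. If they are unbounded, then Lemma~\ref{lem:growth} applies. The return time is bounded, and each orbit meets $\Lambda$ in at most two points. So we obtain (b).
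\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:well}]
Let $Y$ be the part of $H^{-1}(E)$ that lies over $\overline\Omega$. By \eqref{eq:ham} and the regularity of the well, $Y$ is a closed connected $3$-manifold. It is invariant under $\Rcal(q,p)=(q,-p)$, and the fixed set is $\partial\Omega\times\{0\}$.

Choose a metric on $Q$, and set $F(q,p)=-p(\nabla V(q))$ and $\lambda=p\,\dd q+\varepsilon\,\dd F$. Then $\Rcal^*\lambda=-\lambda$. On the Hamiltonian vector field $X_H$,
\[\lambda(X_H)=p\cdot\frac{\partial H}{\partial p}+\varepsilon\,\dd F(X_H).\]
The first term is positive for $p\ne0$, and $\dd F(X_H)=|\nabla V|^2>0$ at the points of $Y$ with $p=0$. So $\lambda(X_H)>0$ on $Y$ for small $\varepsilon>0$. Hence $\lambda|_Y$ is a contact form, and its Reeb flow is a time change of the Hamiltonian flow. Its symmetric orbits are the brake orbits, and Theorem~\ref{thm:main} applies.

It remains to see that $\overline\Omega$ is a disk in case (a). A compact connected surface with nonempty boundary has a nowhere vanishing $1$-form. Rescaling this form gives a continuous section of $Y\to\overline\Omega$. So $\pi_1(\overline\Omega)$ injects in $\pi_1(Y)$, which is finite by \cite{CHHL1}. Therefore $\overline\Omega$ is a disk.
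\end{proof}

\end{document}
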